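\documentclass{article}
\usepackage{times,amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\Crys}{\mathrm{Crys}}
\newcommand{\Unit}{\mathrm{Unit}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{A quiver description of all unit $F$-modules}
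\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a quasi-projective variety over a perfect field of characteristic $p>0$. It is shown that perverse $\bF_p$-sheaves on $U$, and finitely generated unit $F$-modules when $U$ is smooth, are classified by finite dimensional representations of one explicit quadratic algebra. No stratification is fixed and the ramification may be wild. On a product of projective lines, after the modules pulled back from fewer factors are discarded, the algebra can be taken to be free. For a Kummer crystal the representation is a piece of the associated graded of Stadnik's $V$-filtration. As applications, the irreducible mod $p$ representations of the absolute Galois group of $\bF_q(t)$ are classified by $q$-tuples of matrices, and the trace functions of constructible $\bF_q$-sheaves on $\bA^n$ are characterized by finite automata.
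\end{abstract}

\tableofcontents

\section{Introduction}

Over the complex numbers, nearby and vanishing cycles reduce perverse sheaves to linear algebra. A perverse sheaf on a disc with one singular point amounts to two vector spaces and two maps. The gluing constructions of Beilinson \cite{Be} and MacPherson-Vilonen \cite{MV} extend this description, and Gelfand, MacPherson and Vilonen \cite{GMV} obtained quivers with relations for fixed stratifications. On the side of $\mathbb{D}$-modules, the vector spaces are supplied by the $V$-filtration.

In characteristic $p$ the corresponding objects are the finitely generated unit $F$-modules. Emerton and Kisin \cite{EK} identified them with the perverse $\bF_p$-sheaves of Gabber \cite{Ga}. Stadnik \cite{St} constructed a $V$-filtration for tame unit $F$-crystals, with gluing as his main goal. His gluing theorem concerns tame modules on $\bA^1$ which split near the origin, and it keeps the whole module on $\mathbb{G}_m$ as part of the data. He regarded even the tame category as too large for a description by a quiver \cite[5.3]{St}. Later work has related the $V$-filtration to test modules \cite{Stb} and has produced Bernstein-Sato roots for all finitely generated unit $F$-modules on a smooth variety \cite{Ta}. These are local invariants, and they do not classify the modules.

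There are real obstacles to such a classification. The fundamental group of $\bA^1$ is not finitely generated, and groups of extensions are infinite dimensional. Moreover, from dimension two on, wild ramification rules out an exact nearby cycles functor with the usual properties (\ref{nogo}).

This paper shows that a quiver description nevertheless exists, for all unit $F$-modules and in every dimension. Let $k$ be a perfect field containing $\bF_q$, let $X$ be a projective variety over $k$, and let $L$ be an ample line bundle. Consider the graded ring
$$B=\bigoplus_{e\geq 0}\kappa^e\, H^0(X,L^{q^e-1}),\qquad (\kappa^e s)(\kappa^f s')=\kappa^{e+f}s^{q^f}s'.$$
For a closed subscheme $Z\subset X$, the sections with $e\geq1$ which vanish on $Z$ span a two-sided ideal $J_Z$. The main results are as follows.\\

\textbf{Theorems \ref{mainthm} and \ref{freethm}}
\begin{enumerate}
\item Let $L$ be a sufficiently high power of a very ample line bundle. Then $B$ is generated in degree one and has quadratic relations. The category of perverse $\bF_q$-sheaves on $X\setminus Z$ is anti-equivalent to the category of finite dimensional $B$-modules $W$ such that $J_ZW=W$ and no nonzero vector is killed by $J_Z$.
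\item Let $X=(\bP^1)^n$ and $L=\mO(1,\dots,1)$. Then $B$ is a free algebra on $q^n$ Frobenius-semilinear generators. The same classification holds on $X$, modulo the sheaves which are pulled back from $(\bP^1)^{n-1}$.
\end{enumerate}

The required power is explicit and depends neither on $Z$ nor on the sheaf. For example, a perverse $\bF_2$-sheaf on $\bP^1_{\bF_2}$, with any singular points and any ramification, is the same thing as three matrices over $\bF_2$ with
$$ba=ac,\qquad ca=bc,$$
whose images span and whose kernels meet in zero.

The second statement has arithmetic consequences, since there are no relations to solve.\\

\textbf{Theorems \ref{galthm} and \ref{convthm}}
\begin{enumerate}
\item Let $\Lambda$ be a finite extension of $\bF_q$. The irreducible $\Lambda$-representations of the absolute Galois group of $\bF_q(t)$, other than those coming from the constant field, are in explicit bijection with the conjugacy classes of irreducible $q$-tuples of matrices over $\Lambda$, other than those in two explicit families.
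\item A system of functions on the sets $\bA^n(\bF_{q^m})$ which satisfies two evident identities is the trace function of a constructible $\bF_q$-sheaf if and only if the coefficients of its interpolating polynomials are computed by a finite automaton.
\end{enumerate}

By Katz's theorem \cite[4.1.1]{Ka}, a Galois representation is described by a matrix over $\bF_q(t)$ up to Frobenius-twisted conjugation over $\bF_q(t)$. The first statement replaces this by constant matrices up to ordinary conjugation. The free algebra also yields a duality, and an equivalence between categories of sheaves on varieties of different dimensions (\ref{dualcor}).

Several ideas used below come from earlier work. That Cartier operators contract a module into a finite dimensional space underlies Christol's theorem \cite{Ch} and Anderson's trace formula \cite{An}. The removal of nilpotent submodules and quotients follows Blickle-B\"ockle \cite{BB}. The ring $B$ is, up to passing to the opposite ring, the twisted construction of \cite{KSSZ}, a Frobenius analogue of the rings of Artin and Van den Bergh \cite{AV}. The use of regularity to generate Frobenius push forwards is due to Keeler \cite{Ke}. The equivalence is modelled on Beilinson-Bernstein localization, which Haastert \cite{Ha} studied in characteristic $p$, and its exactness is related to the vanishing theorems for perverse $\bF_p$-sheaves in \cite{BBLSZ}. Representations of a free algebra modulo nilpotent ones also occur in the theory of Leavitt algebras \cite{AB}. Finally, Kontsevich \cite[3.5]{Ko} speculated that point counts over finite fields might be described by complex representations of free algebras. Theorem \ref{convthm} is a statement of this kind with coefficients of characteristic $p$.

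Section two collects the results which are quoted. The main theorem is proven in section three. Section four treats the free algebra and compares it with the $V$-filtration, and section five contains the applications.\\

\textbf{Scope.} The classification is global, since it depends on a compactification. It does not produce a $V$-filtration for wild modules, and it does not describe the tensor product. Nothing is claimed for coefficients of characteristic different from $p$.

\section{Preliminary information}

This section recalls a theorem of Mumford, the Riemann-Hilbert correspondence, and a description of quotient categories. Throughout the paper $q$ is a power of $p$, the field $k$ is perfect and contains $\bF_q$, and $F$ is the $q$-th power Frobenius.

\subsection{Regularity}

Let $H$ be a very ample line bundle on a projective $k$-scheme $X$. A coherent sheaf $\mG$ is called regular if $H^i(\mG\otimes H^{-i})=0$ for all $i>0$.

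\begin{thm}\label{mumford}\cite[Lecture 14]{Mum} A regular sheaf $\mG$ is globally generated. For every $j\geq0$, the sheaf $\mG\otimes H^j$ has no higher cohomology and the map $H^0(\mG)\otimes H^0(H^j)\to H^0(\mG\otimes H^j)$ is surjective.
\end{thm}

\begin{cor}\label{keeler} If $\mG$ is any coherent sheaf and $m>\dim X$, then $F^e_*\mG\otimes H^m$ is globally generated for $e\gg0$.
\end{cor}
\begin{proof} For $1\leq i\leq\dim X$ one has $H^i(F^e_*\mG\otimes H^{m-i})=H^i(\mG\otimes H^{q^e(m-i)})$. This vanishes for $e\gg0$ by Serre's theorem.
\end{proof}

\subsection{Unit $F$-modules, Cartier crystals, and perverse sheaves}

In this subsection $X$ is a quasi-projective $k$-scheme.

\begin{df} A Cartier module is a quasi-coherent sheaf $\mM$ with an $\mO_X$-linear map $\kappa:F_*\mM\to\mM$. It is nilpotent if $\kappa^e=0$ for some $e$. The category $\Crys(X)$ is the Serre quotient of the coherent Cartier modules by the nilpotent ones.
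\end{df}

Suppose that $X$ is smooth. A unit $F$-module is a quasi-coherent sheaf $\mN$ with an isomorphism $F^*\mN\cong\mN$. Any map $\beta:\mG\to F^*\mG$ generates a unit $F$-module $\varinjlim F^{e*}\mG$. Those generated by a coherent $\mG$ form the category $\Unit(X)$ of finitely generated unit $F$-modules. For these $\beta$ can be chosen injective, and $\mG$ is then called a root. A unit submodule of a finitely generated unit module is finitely generated. Every unit module is functorially a module over Grothendieck's ring of differential operators. These facts are in \cite{Lyu} and \cite{EK}.

Let $C:F_*\omega_X\to\omega_X$ be the Cartier operator. The map $\beta$ makes $\mG\otimes\omega_X$ into a Cartier module, with structure map
$$F_*(\mG\otimes\omega_X)\xrightarrow{\ \beta\ }F_*(F^*\mG\otimes\omega_X)=\mG\otimes F_*\omega_X\xrightarrow{\ C\ }\mG\otimes\omega_X.$$

\begin{thm}\label{rh} Let $\Perv(X)$ be the category of constructible perverse $\bF_q$-sheaves on $X_{\acute{e}t}$.
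\begin{enumerate}
\item (\cite{Sch}, \cite{Ba}, \cite{BB}) There is an anti-equivalence between $\Crys(X)$ and $\Perv(X)$ which commutes with restriction to open sets. All objects have finite length.
\item (\cite[\S5]{BB}, \cite{EK}) Let $X$ be smooth. Sending $\mG\otimes\omega_X$ to the unit module generated by $\beta$ is an equivalence $\Crys(X)\simeq\Unit(X)$. The solution functor $Sol$ is an anti-equivalence from $\Unit(X)$ to $\Perv(X)$, and it commutes with smooth pull back up to a shift.
\item (\cite{Ga}, \cite{EK2}) The simple objects of $\Perv(X)$ correspond to pairs $(x,\rho)$, where $x$ is a point of the scheme $X$ and $\rho$ is an irreducible continuous $\bF_q$-representation of the absolute Galois group of $k(x)$. The support is the closure of $x$, and the stalk at $x$ is a shift of $\rho$.
\end{enumerate}
\end{thm}

If $\mN$ is generated by $\beta$ and $\mG$ is a vector bundle, the free resolution \cite[5.3.3]{EK} identifies $Sol(\mN)[-\dim X]$ with the complex of \'etale sheaves
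\begin{equation}\label{solcx}
\mG^\vee\longrightarrow\mG^\vee,\qquad y\mapsto y-F^*(y)\circ\beta,
\end{equation}
placed in degrees $0$ and $1$.

\subsection{Minimal objects}

\begin{lem}\label{minlem} Let $\mathsf A$ be an abelian category whose objects have finite length, and let $\mathsf S$ be a Serre subcategory. Call an object minimal if it has no nonzero subobject and no nonzero quotient in $\mathsf S$. Then the full subcategory of minimal objects maps equivalently to $\mathsf A/\mathsf S$. The simple objects of $\mathsf A/\mathsf S$ correspond to the simple objects of $\mathsf A$ which are not in $\mathsf S$.
\end{lem}
\begin{proof} The morphisms from $M$ to $N$ in $\mathsf A/\mathsf S$ form the colimit of the groups $Hom(M',N/N')$ with $M/M'$ and $N'$ in $\mathsf S$. For minimal objects this is $Hom(M,N)$. Given any object, take its smallest subobject with quotient in $\mathsf S$, and divide that by its largest subobject in $\mathsf S$. The result is minimal and is isomorphic to the given object in $\mathsf A/\mathsf S$. The last statement follows from the exactness of the quotient functor.
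\end{proof}

\begin{rem}\label{coeff} The two operations in the proof are functorial. So if $\mathsf A$ is $\bF_q$-linear and $\Lambda$ is a finite extension of $\bF_q$, passing to the quotient commutes with passing to objects with an action of $\Lambda$.
\end{rem}

\section{The quiver description on $U=X\setminus Z$}

The first subsection explains why a global construction is used. In the remaining subsections $X$ is a projective $k$-scheme of dimension $n\geq1$ with $H^0(X,\mO_X)=k$, and $L$ is an ample line bundle.

\subsection{Motivating example: an obstruction to exact nearby cycles}

Beilinson's gluing rests on the exactness of nearby cycles. Let $k$ be algebraically closed, let $S=Spec\,k[x,t,(1+t)^{-1}]$, and let $S_0$ be the divisor $t=0$. The automorphism $g(x,t)=((1+t)x,t)$ preserves $t$ and is the identity on $S_0$. Any intrinsic notion of nearby cycles along $t$ is therefore unchanged by $g$.

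\begin{pro}\label{nogo} There is no exact functor $\Psi$ from $\bF_q$-local systems on $S\setminus S_0$ to $\bF_q$-local systems on $S_0$ such that $\Psi\circ g^*\simeq\Psi$ and such that, on local systems defined on all of $S$, the functor $\Psi$ is isomorphic to restriction to $S_0$.
\end{pro}
\begin{proof} By acting on self-extensions of the constant sheaf, $\Psi$ would give an additive map $\psi:H^1(S\setminus S_0,\bF_q)\to H^1(S_0,\bF_q)$ with $\psi g^*=\psi$. Write $[f]$ for the class of the covering $y^q-y=f$. Since $g^*[x/t]=[x/t]+[x]$, it follows that $\psi[x]=0$. But $[x]$ is defined on $S$, and its restriction to $S_0=\bA^1$ is not zero.
\end{proof}

\subsection{Definitions}

Let $B=\bigoplus_{e\geq0}B_e$ be the ring defined in the introduction, and put $B_+=\bigoplus_{e\geq1}B_e$. Each $B_e$ is a bimodule over $B_0=k$. As a right vector space it is $H^0(L^{q^e-1})$. As a left vector space it is $H^0(F^e_*L^{-1}\otimes L)$, by the projection formula. It is finite dimensional on both sides.

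\begin{df} For a Cartier module $\mM$, put $\Gamma(\mM)=H^0(X,\mM\otimes L)$. This is a left $B$-module on which $\kappa^es$ acts by
$$H^0(\mM\otimes L)\xrightarrow{\ s\ }H^0(\mM\otimes L^{q^e})=H^0(F^e_*\mM\otimes L)\xrightarrow{\ \kappa^e\ }H^0(\mM\otimes L).$$
\end{df}

Let $\mP=\bigoplus_{e\geq0}F^e_*L^{-1}$ be the free Cartier module on $L^{-1}$, where $\kappa$ shifts the summands. Then $\Gamma(\mM)=Hom(\mP,\mM)$ and $\Gamma(\mP)=B$. Thus $B$ acts on $\mP$ from the right, and an element $b\in B_e$ maps the summand $L^{-1}$ to $F^e_*L^{-1}$ by the section $b$. The functor $\Gamma$ has the left adjoint
$$\Delta(W)=\mP\otimes_BW.$$

\begin{df} Let $\md(B)$ be the category of left $B$-modules of finite dimension over $k$. For a two-sided ideal $J$, let $\nil(J)$ be the Serre subcategory of modules killed by a power of $J$. A module $W$ is called $J$-minimal if $JW=W$ and no nonzero vector of $W$ is killed by $J$. The modules in $\nil(B_+)$ are called nilpotent, and the $B_+$-minimal modules are called minimal.
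\end{df}

A module is $J$-minimal exactly when it has no nonzero submodule or quotient in $\nil(J)$. So by \ref{minlem} the $J$-minimal modules form a category equivalent to $\md(B)/\nil(J)$.

\subsection{Generators and relations}

\begin{pro}\label{quad} Let $H$ be very ample, and choose $r\geq0$ such that $H^i(X,H^j)=0$ for all $i>0$ and $j\geq r$. Let $L=H^m$ with $m\geq2n+r$. Then $B$ is the quotient of the tensor algebra of the bimodule $B_1$ by the relations
$$\sum_i(\kappa s_i)(\kappa s_i')=0\qquad\text{whenever}\qquad\sum_is_i^qs_i'=0.$$
\end{pro}
\begin{proof} For $1\leq i\leq n$ put $j_i=q(m-i)-m$, and note that $j_i\geq m-2n\geq r$. The sheaf $\mE=F_*L^{-1}\otimes L$ is regular, because $H^i(\mE\otimes H^{-i})=H^i(H^{j_i})=0$. Hence there is an exact sequence
$$0\to\mR\to\mO_X\otimes_kB_1\to\mE\to0.$$
By \ref{mumford} it stays exact on global sections after twisting by $H^j$ with $j\geq0$. The long exact sequence and \ref{mumford} then give $H^i(\mR\otimes H^j)=0$ for $i>0$ and $j\geq r$. It follows that $\mE'=F_*(\mR\otimes L^{-1})\otimes L$ is also regular, since $H^i(\mE'\otimes H^{-i})=H^i(\mR\otimes H^{j_i})=0$.

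Twisting by $L^{q^e-1}$ and taking sections gives exact sequences
$$0\to R_e\to B_e\otimes_kB_1\to B_{e+1}\to0,\qquad R_e=H^0(\mR\otimes L^{q^e-1}),$$
in which the surjection is the multiplication of $B$. In particular $B$ is generated by $B_1$. For $e\geq1$, left multiplication by $\kappa^{e-1}s$ takes an element $\sum\kappa s_i\otimes b_i$ of $R_1$ to $\sum\kappa^es^qs_i\otimes b_i$. So the map $B_{e-1}\otimes R_1\to R_e$ is the multiplication map
$$H^0(L^{q^{e-1}-1})\otimes H^0(\mE')\to H^0(\mE'\otimes L^{q^{e-1}-1})=R_e,$$
which is surjective by \ref{mumford}. Thus $B_{e+1}=(B_e\otimes B_1)/B_{e-1}R_1$, and induction on $e$ shows that $R_1$ generates all the relations.
\end{proof}

\subsection{Localization}

\begin{thm}\label{locthm} Assume that $B$ is generated by $B_1$. Let $\mathsf K$ be the category of coherent Cartier modules $\mM$ for which $\Gamma(\mM)$ is nilpotent.
\begin{enumerate}
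\item The functors $\Gamma$ and $\Delta$ exchange coherent Cartier modules and finite dimensional $B$-modules, and both preserve nilpotence.
\item $\mathsf K$ is a Serre subcategory. The functors $\Gamma$ and $\Delta$ induce inverse equivalences
$$\Crys(X)/\mathsf K\simeq\md(B)/\nil(B_+).$$
\item If $L=H^m$ with $H$ very ample and $m>n$, then every object of $\mathsf K$ is nilpotent.
\end{enumerate}
\end{thm}
\begin{proof}\
\begin{enumerate}
\item The statements about $\Gamma$ are clear. Consider the evaluation map $L^{-1}\otimes_kB_e\to F^e_*L^{-1}$. After twisting by $L^{q^f}$, it induces on global sections the multiplication $B_f\otimes B_e\to B_{e+f}$, which is surjective. For $f\gg0$ the twisted target is globally generated, so the evaluation map is surjective. Consequently
\begin{equation}\label{image}
\kappa^e\Delta(W)\ \text{ is the image of }\ L^{-1}\otimes_kB_eW\to\Delta(W)\qquad(e\geq0).
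\end{equation}
The case $e=0$ shows that $\Delta(W)$ is coherent when $W$ is finite dimensional. Large $e$ shows that $\Delta$ preserves nilpotence.

\item Call an arbitrary $B$-module torsion if each element is killed by some $B_e$. Since $B_f$ is finite dimensional and $B_{e+f}=B_eB_f$, the torsion modules form a Serre subcategory. A finite dimensional module is torsion exactly when it is nilpotent.

First it will be shown that $\Gamma$ is exact modulo torsion on quasi-coherent Cartier modules. It is left exact. Let $\mM\to\mM''$ be surjective and let $w\in\Gamma(\mM'')$. Let $\mG''$ be the image of $w:L^{-1}\to\mM''$, and choose a coherent subsheaf $\mG\subset\mM$ which maps onto $\mG''$. For $e\gg0$ the map $H^0(\mG\otimes L^{q^e})\to H^0(\mG''\otimes L^{q^e})$ is surjective. So $sw$ lifts to $H^0(\mM\otimes L^{q^e})$ for every $s\in H^0(L^{q^e-1})$. Applying $\kappa^e$ shows that $B_ew$ lies in the image of $\Gamma(\mM)$. This proves exactness, and it follows that $\mathsf K$ is a Serre subcategory.

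The unit $W\to\Gamma\Delta(W)$ is an isomorphism for free modules. Both of its sides are right exact modulo torsion. A free presentation therefore shows that the unit has torsion kernel and cokernel for every $W$. For $W$ in $\md(B)$ it is an isomorphism modulo nilpotent modules.

Let $\epsilon:\Delta\Gamma(\mM)\to\mM$ be the counit at a coherent $\mM$. The map $\Gamma(\epsilon)$ is a left inverse of the unit at $\Gamma(\mM)$, so it is an isomorphism modulo nilpotent modules. By exactness, the kernel and cokernel of $\epsilon$ lie in $\mathsf K$. In the same way, if a map $h$ in $\md(B)$ has nilpotent kernel and cokernel, then so does $\Gamma\Delta(h)$, and hence $\Delta(h)$ has kernel and cokernel in $\mathsf K$. A Serre quotient is the localization at such maps. So both functors descend to the quotients, where the unit and counit are isomorphisms.

\item By \ref{keeler}, the quotient $\kappa^e\mM\otimes L$ of $F^e_*\mM\otimes L$ is globally generated for $e\gg0$. So the image of $\epsilon$ contains $\kappa^e\mM$. If $\Gamma(\mM)$ is nilpotent, this image is nilpotent by the first part, and then so is $\mM$.\qedhere
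\end{enumerate}
\end{proof}

\subsection{Gluing along a closed subscheme}

Let $Z\subset X$ be a closed subscheme with ideal sheaf $\mI$, and put
$$U=X\setminus Z,\qquad J_Z=\bigoplus_{e\geq1}\kappa^eH^0(\mI\otimes L^{q^e-1}).$$
When $Z$ is empty, $J_Z=B_+$.

\begin{thm}\label{mainthm}(Main Theorem) Let $L$ be as in \ref{quad}, so that $B$ is quadratic.
\begin{enumerate}
\item $\Perv(X)$ is anti-equivalent to the category of minimal $B$-modules. The sheaves supported on $Z$ correspond to the modules killed by a power of $J_Z$.
\item $\Perv(U)$ is anti-equivalent to the category of $J_Z$-minimal $B$-modules. If $U$ is smooth, the latter category is equivalent to $\Unit(U)$.
\end{enumerate}
\end{thm}
\begin{proof} By \ref{quad} and \ref{locthm}, the functor $\Gamma$ identifies $\Crys(X)$ with $\md(B)/\nil(B_+)$. In view of \ref{rh} and \ref{minlem}, the first part reduces to the following claim: for a coherent Cartier module $\mM$, the restriction $\mM|_U$ is nilpotent if and only if $\Gamma(\mM)$ lies in $\nil(J_Z)$.

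Suppose that $\mM|_U$ is nilpotent. For large $e$ the submodule $\mM'=\kappa^e\mM$ is supported on $Z$, so $\mI^N\mM'=0$ for some $N$. The ideal $J_Z^N$ is spanned by elements $\kappa^fs$ where $s$ is a section of $\mI^N\otimes L^{q^f-1}$, so it kills $\Gamma(\mM')$. The quotient $\Gamma(\mM)/\Gamma(\mM')$ embeds in the nilpotent module $\Gamma(\mM/\mM')$. Hence $\Gamma(\mM)$ lies in $\nil(J_Z)$.

Conversely, let $W$ be a module in $\md(B)$ with $J_ZW=0$. By \ref{keeler}, for $e\gg0$ the subsheaf $F^e_*(\mI\otimes L^{-1})$ of $\mP$ is contained in $L^{-1}\cdot J_Z$. Its product with $W$ therefore vanishes in $\Delta(W)$. Over $U$ this subsheaf is all of $F^e_*L^{-1}$, so $\kappa^e\Delta(W)|_U=0$. Since $\Delta$ is right exact, $\Delta(W)|_U$ is nilpotent for every $W$ in $\nil(J_Z)$. The counit $\Delta\Gamma(\mM)\to\mM$ has nilpotent cokernel, and the claim follows.

Let $j:U\to X$ be the inclusion. The functor $j^*:\Perv(X)\to\Perv(U)$ is exact and has the fully faithful left adjoint ${}^pH^0j_!$. So it identifies $\Perv(U)$ with the quotient of $\Perv(X)$ by the sheaves supported on $Z$. By the claim, this quotient is anti-equivalent to $\md(B)/\nil(J_Z)$. The second part now follows from \ref{minlem} and \ref{rh}.
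\end{proof}

\begin{cor} The simple finite dimensional $B$-modules other than $B/B_+$ are in bijection with the pairs $(x,\rho)$ of \ref{rh}. The module attached to $(x,\rho)$ is killed by $J_Z$ exactly when $x\in Z$.
\end{cor}
\begin{proof} Combine \ref{mainthm} with \ref{rh} and \ref{minlem}. A simple module which is killed by a power of $J_Z$ is killed by $J_Z$.
\end{proof}

\begin{rem} For $X=\bP^1$ one may take $L=\mO(2)$. The generators are $y_i=\kappa t^i$ for $0\leq i\leq2q-2$, and the relations are $y_{i+1}y_j=y_iy_{j+q}$. For $k=\bF_2$ this is the example in the introduction. Its four nonzero one dimensional solutions correspond to the three rational points and the constant sheaf.
\end{rem}

\begin{rem} The passage to minimal modules cannot be avoided. For $k=\bF_q$, the constant sheaf on $\bA^1$ has an infinite group of self-extensions. This never happens in the category of all finite dimensional modules over a finitely generated $\bF_q$-algebra. The $J_Z$-minimal modules do form an abelian category, but its inclusion into $\md(B)$ is not exact in general.
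\end{rem}

\section{Products of projective lines}

In this section $Y=(\bP^1)^n$, with coordinates $t=(t_1,\dots,t_n)$. For $I\subset\{1,\dots,n\}$, let $D_I$ be the sum of the divisors $t_i=\infty$ with $i\in I$. Let $D$ be the sum of all of them, and take $L=\mO(D)$. This line bundle is too small for \ref{mainthm}. It will be seen that little is lost, and that all the relations disappear.

\subsection{The free algebra}

Let $\Sigma=\{0,\dots,q-1\}^n$. For $a\in\Sigma$ put $\bar a=(q-1,\dots,q-1)-a$ and $z_a=\kappa t^{\bar a}$. The space $H^0(L^{q^e-1})$ consists of the polynomials of degree less than $q^e$ in each variable. By the uniqueness of expansions in base $q$, the words of length $e$ in the $z_a$ form a basis of $B_e$. So $B$ is generated over $k$ by the $z_a$, subject only to the rule $z_ac^q=cz_a$ for $c\in k$.

A $B$-module is thus a vector space $W$ with an arbitrary tuple $A=(A_a)_{a\in\Sigma}$ of $q^{-1}$-linear operators. It is minimal when $\sum A_aW=W$ and $\bigcap Ker(A_a)=0$.

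\begin{df} An object of $\Unit(Y)$ is called degenerate if each of its composition factors is pulled back along one of the $n$ projections $Y\to(\bP^1)^{n-1}$. These objects form a Serre subcategory $\Deg$. The same name is used for the corresponding perverse sheaves.
\end{df}

\begin{lem}\label{pblem} Let $\pi:Y'\times\bP^1\to Y'$ be the projection, with $Y'$ smooth, and let $\mN'$ be a unit $F$-module on $Y'$. Every unit submodule of $\pi^*\mN'$ is the pull back of a unit submodule of $\mN'$.
\end{lem}
\begin{proof} Assume that $Y'$ is affine, and let $N'$ be the module of sections of $\mN'$. Over $Y'\times\bA^1$ the submodule is a subspace of $N'[t]$ which is stable under $t$ and under the divided powers $\partial_t^{[i]}$. Applying $\partial_t^{[d]}$ to an element of degree $d$ gives its leading coefficient. By induction on $d$, the submodule contains all coefficients of its elements, so it equals $N''[t]$ for some $N''\subset N'$. The same holds on the other chart. The two submodules of $N'$ agree, as one sees over $Y'\times\mathbb{G}_m$. Finally, $N''$ is a unit submodule because $\pi$ is faithfully flat.
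\end{proof}

Identify $\omega_Y$ with $\mO(-2D)$ by means of $dt=dt_1\cdots dt_n$. For a unit module $\mN$ this gives $\Gamma(\mN\otimes\omega_Y)=H^0(\mN(-D))$. A computation on each factor shows that
\begin{equation}\label{split}
F_*\mO(-D_I)=\bigoplus_{a\in\Sigma}t^a\,\mO(-D_{I\cup\mathrm{supp}(a)}),
\end{equation}
where $\mathrm{supp}(a)=\{i\mid a_i\neq0\}$. Tensor the case $D_I=D$ with $\mN$ and use $F^*\mN\cong\mN$. It follows that each $u\in H^0(\mN(-D))$ can be written uniquely as $\sum t^aF(u_a)$ with $u_a\in H^0(\mN(-D))$. The form $C(t^{\bar a+b}dt)$ is $dt$ for $a=b$ and is zero for all other $a,b\in\Sigma$. Hence $u_a=z_au$, that is,
\begin{equation}\label{digits}
u=\sum_{a\in\Sigma}t^aF(z_au).
\end{equation}

\begin{thm}\label{freethm} The category $\Unit(Y)/\Deg$ is equivalent to the category of minimal tuples $(A_a)_{a\in\Sigma}$ of $q^{-1}$-linear operators on finite dimensional vector spaces.
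\end{thm}
\begin{proof} By \ref{locthm}, \ref{rh} and \ref{minlem}, it suffices to show that $\mathsf K$ corresponds to $\Deg$. Let $\mG$ be a root of $\mN$. Then $\mN$ is the union of the sheaves $F^{e*}\mG$, and $\kappa^e$ maps $F^{e*}\mG\otimes\omega_Y$ into $\mG\otimes\omega_Y$. So $H^0(\mN(-D))$ is torsion modulo its submodule $\Gamma(\mG\otimes\omega_Y)$. By (\ref{digits}) it has no nonzero torsion element. Hence $\mN$ lies in $\mathsf K$ if and only if $H^0(\mN(-D))=0$.

This vanishing holds for every pull back, because $H^0(\bP^1,\mO(-1))=0$. It remains to show that a simple $\mN$ with $H^0(\mN(-D))=0$ is a pull back.

Choose $c\geq0$ with $H^0(\mN(cD))\neq0$, and $e$ with $q^e>c$. The sheaf $F^e_*\mO(cD)$ is a direct sum of line bundles of the form $\mO(-D_I)$, and
$$H^0(\mN(cD))=H^0(\mN\otimes F^e_*\mO(cD)).$$
So $E=H^0(\mN(-D_I))$ is nonzero for some $I$. Take $I$ maximal with this property. By assumption there is an index $i\notin I$. By (\ref{split}) and maximality, each $u\in E$ has a unique expression $u=\sum t^aF(u_a)$ with $u_a\in E$, where $a$ runs over the elements of $\Sigma$ supported in $I$. Define
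$$\beta:\mO(D_I)\otimes_kE\to F^*(\mO(D_I)\otimes_kE),\qquad u\mapsto\sum t^a\otimes u_a.$$
The evaluation map $\mO(D_I)\otimes E\to\mN$ is nonzero and is compatible with $\beta$ and $\mN\cong F^*\mN$. Since $\mN$ is simple, it is a quotient of the unit module generated by $\beta$. But $\beta$ is pulled back along the projection which forgets $t_i$. By \ref{pblem}, $\mN$ is the pull back of a unit module on $(\bP^1)^{n-1}$. That module is finitely generated, since it is the restriction of $\mN$ to $t_i=0$.
\end{proof}

\subsection{Compatibility with the $V$-filtration}

Let $n=1$, let $k$ be algebraically closed, and let $l$ be prime to $p$. A representation $\rho$ of $\mu_l$ over $\bF_q$ defines a Kummer crystal on $\mathbb{G}_m$, with module of sections
$$N=(\rho\otimes_{\bF_q}k[t^{\pm1/l}])^{\mu_l}=\bigoplus_{\lambda\in\frac1l\mathbb{Z}}N_\lambda.$$
Here $N_\lambda$ is the part of degree $\lambda$ in $t$. The filtration of \cite[3.1]{St} is $V^\lambda N=\bigoplus_{\mu\geq\lambda}N_\mu$, so that $N_\lambda=Gr_V^\lambda N$. Let $\mN$ be the push forward of this crystal to $\bP^1$.

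\begin{pro}\label{vcomp} The minimal tuple attached to $\mN$ is the space $\bigoplus_{-1\leq\lambda\leq0}Gr^\lambda_VN$. On it, $z_a$ is the inverse of $t^aF:Gr_V^{(\lambda-a)/q}N\to Gr_V^\lambda N$ when $(\lambda-a)/q\in\frac1l\mathbb{Z}$, and is zero on the other summands.
\end{pro}
\begin{proof} One has $H^0(\mN(-D))=N$. For each $\lambda$ exactly one digit $a$ has $(\lambda-a)/q\in\frac1l\mathbb{Z}$, so the description of $z_a$ on all of $N$ follows from (\ref{digits}). The maps $\lambda\mapsto(\lambda-a)/q$ preserve $[-1,0]$ and divide the distance to this interval by at least $q$. Since the degrees are discrete, $W=\bigoplus_{-1\leq\lambda\leq0}N_\lambda$ is a submodule and $N/W$ is torsion. The same is true of $\Gamma(\mG\otimes\omega_Y)$ for a root $\mG$, so these two modules are isomorphic modulo nilpotent modules.

The $z_a$ have no common kernel, by (\ref{digits}). For each $\lambda\in[-1,0]$ some digit $a$ has $q\lambda+a\in[-1,0]$, so their images span $W$. Thus $W$ is minimal.
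\end{proof}

In the Kummer case, then, the tuple consists of the nearby and vanishing cycles of \cite{St}.

\subsection{Compatibility with the Riemann-Hilbert correspondence}

From now on $k=\bF_q$, so that the operators $A_a$ are linear. Put $A(t)=\sum_aA_at^a$.

\begin{df} Let $\mS_A$ be the \'etale sheaf on $\bA^n$ of $\bF_q$-linear maps $y:W\to\mO$ such that
$$y(w)=\sum_{a\in\Sigma}t^a\,y(A_aw)^q\qquad\text{for all }w\in W.$$
In terms of a basis, $y$ is a row vector with $y=y^{(q)}A(t)$, where $y^{(q)}$ is obtained by raising each entry to the $q$-th power.
\end{df}

\begin{pro}\label{solpro} Let $\mN_A$ be the unit module corresponding to $\Delta(W)$.
\begin{enumerate}
\item The restriction of $Sol(\mN_A)$ to $\bA^n$ is $\mS_A[n]$.
\item At a point $x\in\bA^n(\bF_{q^m})$, the trace of the geometric Frobenius on $\mS_A$ is the trace of the matrix $P=A(x^{q^{m-1}})\cdots A(x^q)A(x)$.
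\end{enumerate}
\end{pro}
\begin{proof}\
\begin{enumerate}
\item The map $L^{-1}\otimes B_e\to F^e_*L^{-1}$ is a surjection of vector bundles of the same rank, so it is an isomorphism. Hence $\Delta(W)=L^{-1}\otimes W=\mO(D)\otimes W\otimes\omega_Y$. Its Cartier structure is determined by $\kappa(w\otimes t^{\bar a}dt)=A_aw\otimes dt$. This is the structure attached to the map
$$\beta=A(t):\mO(D)\otimes W\to\mO(qD)\otimes W.$$
Over $\bA^n$ the differential in (\ref{solcx}) is therefore $y\mapsto y-y^{(q)}A(t)$. This is an \'etale endomorphism of a vector group, so it is surjective on geometric fibers and hence as a map of \'etale sheaves. Its kernel is $\mS_A$.

\item The stalk is the space of fixed vectors of $\tau(y)=y^{(q)}A(x)$ over $\overline{\bF}_q$. By Lang's theorem it is an $\bF_q$-structure on the stable image of $\tau$. One has $\tau^m(y)=y^{(q^m)}P$, and $P$ has entries in $\bF_{q^m}$. So the stable image of $\tau$ is the stable image of right multiplication by $P$. A fixed vector satisfies $y^{(q^{-m})}=yP$. The trace of the geometric Frobenius is therefore the trace of $P$ on its stable image, which is $\tr P$.\qedhere
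\end{enumerate}
\end{proof}

\section{Applications to $\bA^n_{\bF_q}$}

Theorem \ref{freethm} will now be used to recover Galois representations and trace functions from linear algebra. Let $\Lambda$ be a finite extension of $\bF_q$. A perverse $\Lambda$-sheaf is a perverse $\bF_q$-sheaf with an action of $\Lambda$. So by \ref{freethm} and \ref{coeff},
\begin{equation}\label{lambda}
(\Perv(Y,\Lambda)/\Deg)^{op}\simeq\{\text{minimal $q^n$-tuples of matrices over }\Lambda\}.
\end{equation}

\subsection{Representations of the Galois group of $\bF_q(t)$}

Let $K=\bF_q(t)$. A representation of $Gal(K^{sep}/K)$ is called constant if it factors through $Gal(\overline{\bF}_q/\bF_q)$. For a tuple $A=(A_0,\dots,A_{q-1})$ of operators on a finite dimensional $\Lambda$-vector space $W$, let $\rho_A$ be the generic stalk of $\mS_A$, with $\Lambda$ acting through $W$. The tuple is irreducible if $W$ is nonzero and has no invariant $\Lambda$-subspace other than $0$ and $W$.

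\begin{df} The tuple $A$ is called punctual if $A(t)=T$, or if $A(t)=T(t-\alpha)^{q-1}$ with $\alpha T=T\alpha^q$. Here $T$ and $\alpha$ are matrices over $\Lambda$.
\end{df}

\begin{thm}\label{galthm} If $A$ is irreducible and not punctual, then $\rho_A$ has exactly one composition factor which is not constant. Sending $A$ to this factor is a bijection
$$\left\{\begin{array}{c}\text{irreducible, non-punctual $q$-tuples}\\ \text{of matrices over $\Lambda$, up to conjugacy}\end{array}\right\}\to\left\{\begin{array}{c}\text{irreducible, non-constant continuous}\\ \text{$\Lambda$-representations of $Gal(K^{sep}/K)$}\end{array}\right\}.$$
\end{thm}
\begin{proof} By (\ref{lambda}) and \ref{minlem}, the irreducible tuples with $A(t)\neq0$ correspond to the simple perverse $\Lambda$-sheaves on $\bP^1$ which are not degenerate. The sheaf attached to $A$ is the only composition factor of $Sol(\mN_A)$ which is not degenerate. By \ref{rh}, these simple sheaves are of two kinds. Some are supported at a closed point. The others correspond, through their generic stalks, to the irreducible representations which are not constant. The generic stalk is an exact functor, and it takes $Sol(\mN_A)$ to $\rho_A$ by \ref{solpro}. It therefore remains to show that the first kind corresponds to the punctual tuples.

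A coherent Cartier module with finite support in $\bA^1$ is a finite dimensional space with operators $\alpha=t$ and $T=\kappa$ such that $\alpha T=T\alpha^q$. Applying $\Gamma$ gives the tuple $A_a=T\alpha^{q-1-a}$, for which $A(t)=T(t-\alpha)^{q-1}$. Similarly, a Cartier module on the reduced point $\infty$ gives $A(t)=T$. So every punctual tuple comes from a crystal with finite support.

Conversely, consider a simple crystal supported at a closed point with ideal $\mathfrak m$. Represent it by a Cartier module $M$ on which $\kappa$ is surjective. Then $M$ is a finite set, so $\kappa$ is bijective, and $\mathfrak mM=\kappa^e(\mathfrak m^{q^e}M)=0$ for large $e$. The tuple $\Gamma(M)$ is therefore punctual. One of its operators is the invertible map $T$, so it is minimal. Hence it is the tuple attached to the crystal.
\end{proof}

\begin{rem} The smallest case is $\Lambda=\bF_q$ with matrices of size one. Then $A(t)$ is a polynomial of degree less than $q$, and $\rho_A$ is the Kummer character given by $y^{q-1}=1/A(t)$. In general the matrices may be larger than the dimension of the irreducible representation which they classify.
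\end{rem}

\subsection{Duality and change of dimension}

Constructible $\bF_p$-sheaves in characteristic $p$ have no Verdier duality (see the introduction of \cite{Ba}). The free algebra has symmetries which do not come from geometry, and one of them is a duality.

\begin{cor}\label{dualcor}\
\begin{enumerate}
\item The category $\Perv(Y,\Lambda)/\Deg$ has an exact contravariant involution, given on tuples by transposition.
\item If $\Lambda$ contains $\bF_{q^n}$, there is an equivalence of abelian categories
$$\Perv((\bP^1_{\bF_q})^n,\Lambda)/\Deg\ \simeq\ \Perv(\bP^1_{\bF_{q^n}},\Lambda)/\Deg.$$
\end{enumerate}
\end{cor}
\begin{proof} Transposition exchanges the two conditions in the definition of a minimal tuple, which gives the first part. By (\ref{lambda}), both categories in the second part are anti-equivalent to the category of minimal $q^n$-tuples over $\Lambda$.
\end{proof}

\subsection{A converse theorem for trace functions}

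Consider a system of functions $\phi_m:\bA^n(\bF_{q^m})\to\bF_q$ for $m\geq1$. If it is the trace function of a constructible $\bF_q$-sheaf, then
\begin{equation}\label{evident}
\phi_m(x^q)=\phi_m(x)\quad\text{and}\quad\phi_{pm}(x)=\phi_m(x)^p\qquad\text{for }x\in\bA^n(\bF_{q^m}).
\end{equation}
The second identity holds because $\tr(g^p)=(\tr g)^p$ in characteristic $p$.

For a word $v=a_{m-1}\cdots a_0$ in the alphabet $\Sigma$, put $[v]=\sum q^ia_i$. The function $\phi_m$ is given by a unique polynomial of degree less than $q^m$ in each variable,
$$\phi_m(x)=\sum_{v\in\Sigma^m}c(v)\,x^{[v]}.$$
This defines a function $c$ on nonempty words. It is called automatic if it factors through a homomorphism to a finite semigroup. Equivalently, it is computed by a finite automaton.

\begin{thm}\label{convthm} For a system $(\phi_m)$ satisfying (\ref{evident}), the following are equivalent.
\begin{enumerate}
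\item It is the trace function of a constructible $\bF_q$-sheaf on $\bA^n$.
\item There is a tuple of matrices over $\bF_q$ such that $c(a_{m-1}\cdots a_0)=\tr(A_{a_{m-1}}\cdots A_{a_0})$ for every nonempty word.
\item The function $c$ is automatic.
\end{enumerate}
\end{thm}
\begin{proof} Expanding the product in \ref{solpro} shows that the second condition says exactly that $(\phi_m)$ is the trace function of $\mS_A$. So it implies the first. It implies the third because the matrices of a given size over $\bF_q$ form a finite semigroup.

To deduce the second condition from the first, it will be shown by induction on $n$ that the sheaves $\mS_A$ generate the Grothendieck group of constructible sheaves on $\bA^n$. For $n=0$ every sheaf is of this form. In general the group is generated by the restrictions of the simple perverse sheaves on $Y$. A degenerate one is pulled back from $n-1$ variables. The pull back of a sheaf $\mS_{A'}$ is again of the form $\mS_A$, so these are covered by induction. Any other simple sheaf differs from some $Sol(\mN_A)$ by degenerate composition factors, by \ref{freethm}, and \ref{solpro} applies. Thus every trace function is an integral combination of those of the $\mS_A$. The coefficients only matter modulo $p$, so they can be taken positive. A direct sum of tuples then gives the second condition.

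Now assume that $c$ is automatic. The first step is to translate (\ref{evident}) into conditions on $c$. Let $\sigma$ denote the cyclic rotation of words, so that $(x^q)^{[v]}=x^{[\sigma v]}$ for $v\in\Sigma^m$ and $x\in\bA^n(\bF_{q^m})$. The first identity gives $c(\sigma v)=c(v)$. Together with $\phi_m^q=\phi_m$, this gives $c(v)\in\bF_q$. Next evaluate $\phi_{pm}$ at a point of $\bA^n(\bF_{q^m})$. The terms are constant on the orbits of $\sigma^m$, and the orbits of size $p$ contribute zero. The fixed words are the powers $u^p$ with $u\in\Sigma^m$, so
$$\phi_{pm}(x)=\sum_{u\in\Sigma^m}c(u^p)\,(x^{[u]})^p.$$
The second identity therefore gives $c(u^p)=c(u)^p$.

The rest of the argument is in the spirit of Berstel and Reutenauer's treatment of cyclic languages \cite{BR}. Extend $c$ to a linear form on the free algebra $B$, with $c(1)=0$. It vanishes on commutators. The $p$-th power map is additive modulo sums of commutators, so
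$$c(b^p)=c(b)^p\qquad\text{for all }b\in B.$$
Let $\overline B$ be the quotient of $B$ by the largest two-sided ideal on which $c$ vanishes. It is finite dimensional, since $c$ is automatic. By the last identity $c$ vanishes on the nilpotent elements of $\overline B$, and hence on its radical. So the radical is zero, and $\overline B=\prod_iM_{d_i}(\Lambda_i)$ for finite extensions $\Lambda_i$ of $\bF_q$. A linear form on this algebra which kills commutators has the shape
$$c(b)=\sum_iTr_{\Lambda_i/\bF_q}(\mu_i\tr b_i),\qquad\mu_i\in\Lambda_i.$$
Apply the identity $c(b^p)=c(b)^p$ to a diagonal matrix with a single entry $\lambda\in\Lambda_i$. This gives $Tr(\mu_i\lambda^p)=Tr(\mu_i^p\lambda^p)$ for all $\lambda$, so $\mu_i\in\bF_p$. Represent each $\mu_i$ by a nonnegative integer $e_i$. Then $c$ is the character of the $B$-module $\bigoplus_i(\Lambda_i^{d_i})^{\oplus e_i}$ over $\bF_q$, which is the second condition.
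\end{proof}

\begin{rem} The theorem applies to any subvariety of $\bA^n$, by extending functions and sheaves by zero.
\end{rem}

\end{document}
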